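\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}

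\begin{document}

\title{Projective Moduli of Semistable Complexes in Any Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Bridgeland semistable objects of any fixed class on a flat projective family $X\to S$ have a moduli space that is projective over $S$, whenever the stability condition is numerical and has a mass--Hom bound. The base may have positive or mixed characteristic, and the fibres may be singular. We then show that Quot spaces in the hearts of these stability conditions are projective. Both results hold on the whole distinguished component of the stability manifold.
\end{abstract}

\maketitle

\section{Introduction}

The moduli theory of coherent sheaves rests on two projectivity theorems that hold in any characteristic. One is Grothendieck's theorem on Quot schemes \cite{Gro}. The other is Langer's theorem on moduli of semistable sheaves \cite{Lan}, which completed the work of Gieseker, Maruyama and Simpson. This paper proves their counterparts for objects of the derived category.

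Our first main result is Theorem \ref{theorem-main}. Let $X\to S$ be a flat projective morphism with $S$ excellent, and let $\sigma$ be a numerical Bridgeland stability condition over $S$ with a mass--Hom bound (see Section \ref{section-masshom}). The theorem says that \emph{the $\sigma$-semistable objects of any class $v$ have an adequate moduli space, that this space is projective over $S$, and that the Bayer--Macr\`i class on it is relatively ample}. The class $v$ need not be primitive, $\sigma$ may lie on walls, and $S$ may be $\Spec \mathbb{Z}$ or the spectrum of any field.

Our second main result is Theorem \ref{theorem-quot}: under the same hypotheses, \emph{the quotients of class $v$ of an object in the heart of $\sigma$ form a projective scheme}, with an explicit polarisation. As far as we know, this is new even over $\mathbb{C}$. By Corollary \ref{coro-dagger}, both theorems apply to every stability condition in the distinguished component that was constructed on flat projective families in \cite{LLL}, following \cite{Li}.

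The stack of complexes is due to Lieblich \cite{Lie}. Semistable reduction for complexes was developed by Abramovich and Polishchuk \cite{AP}, and for PT-stability by Lo \cite{Lo1,Lo2}, who obtained proper algebraic spaces when all semistable objects are stable. Pavel and Tajakka \cite{PaT} proved these spaces projective for coprime rank and degree, and PT-stability is related to Bridgeland stability in \cite{JLMM}. In characteristic zero, Bridgeland semistable objects have proper good moduli spaces \cite{AHLH,BLMNPS}, which carry the strictly nef class of Bayer and Macr\`i \cite{BM}. Their projectivity was posed as a problem in \cite[\S 1.7]{LLL}. It was recently proved by Nuer, Tajakka and Tirabassi \cite{NTT} for smooth complex varieties under a mass--Hom bound, and in \cite{Proj} for the good moduli spaces in the distinguished component.

Outside characteristic zero, even the existence of a moduli space was open in the presence of strictly semistable objects. The automorphism group of a polystable object is a product of general linear groups. Such a group is usually not linearly reductive, so there is no good moduli space, and the slice theorem of \cite{AHR} does not apply. We construct the missing slices from resolutions by line bundles in Section 3, and deduce existence in Section 4. For ampleness on the moduli space we use the strategy of \cite{NTT}, with proofs that work over any algebraically closed field. Ampleness on Quot spaces comes from comparing the universal quotient with its kernel.

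\subsection{Notation}

The base $S$ is an excellent scheme of finite Krull dimension, quasi-projective over a Noetherian affine scheme, and $X\to S$ is flat and projective. We write $\Dc$ for $D^b(X)$ or, more generally, for an $S$-linear strong semiorthogonal component of $D^b(X)$ whose projection has finite cohomological amplitude, as in \cite{BLMNPS}. Subscripts denote base change, and pullbacks of complexes are derived. A \emph{family} over $T\to S$ is a $T$-perfect complex on $X_T$ with fibres in $\Dc_t$. The symbols $H^i$, $\tau^{>a}$, $D^{\leq a}$ and $D^{\geq a}$ refer to the standard t-structure.

The letter $R$ denotes a discrete valuation ring essentially of finite type over $S$, with uniformiser $\varpi$ and field of fractions $K$.

\section{Background}

Here we collect the results that we quote, together with two short lemmas.

\subsection{Stability Conditions over a Base}

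Let $\sigma=(Z,\Pc)$ be a stability condition on $\Dc$ over $S$ with respect to a lattice $\Lambda$, in the sense of \cite[Definition 21.15]{BLMNPS}. For an interval $I$, the category $\Pc(I)$ consists of the objects whose Harder--Narasimhan (HN) factors have phases in $I$. We put $\Ac=\Pc(0,1]$. The following facts hold in any characteristic \cite[Sections 13, 14, 20 and 21]{BLMNPS}.

\begin{enumerate}
\item[(F1)] There is an induced stability condition on $\Dc_k$ for every field $k$ over $S$, compatible with field extensions. For each $c>0$, the semistable objects with $|Z|\leq c$, over all these fields, have finitely many classes in $\Lambda$.
\item[(F2)] In a family, the class of the fibres is locally constant. Lying in $\Pc(I)$ and being geometrically stable are open conditions.
\item[(F3)] The semistable objects of a given class and phase form an open substack of Lieblich's stack, of finite type and universally closed over $S$. Every $K$-point of it extends to an $R$-point \cite[Lemma 21.22 and Theorem 21.24]{BLMNPS}.
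\item[(F4)] There is a bounded t-structure on $\Dc_R$, with heart $\Ac_R$, for which restriction to the generic fibre and pushforward from the closed fibre are t-exact.
\end{enumerate}

Call an object of $\Ac_R$ \emph{torsion-free} if $\varpi$ acts injectively on it. By (F4) and the long exact sequence of multiplication by $\varpi$, the torsion-free objects are exactly the families over $R$ with both fibres in $\Ac$.

We write $\Mc$ for the stack in (F3), for a fixed class $v$ and a fixed phase. When discussing $\Mc$ we assume it is nonempty, and use the action of $\mathbb{C}$ on stability conditions to arrange that
\[
 \text{the phase is $1$ and } Z(v)=-1.
\]
There are no negative Ext groups between objects of $\Pc(1)$. Hence the functor of morphisms between two families in $\Mc$ is represented by an affine scheme, and $\Mc$ has affine diagonal.

\subsection{Mass--Hom Bounds and Determinants}\label{section-masshom}

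The \emph{mass} $m(F)$ of an object $F$ is the sum of $|Z|$ over its HN factors. For $0<\ep<1$, the identities $1+\cos\theta=\cot(\theta/2)\sin\theta$ and $1-\cos\theta=\tan(\theta/2)\sin\theta$ give
\begin{align}
 m(F)&\leq \cot(\pi\ep/2)\im Z(F)-\re Z(F) &&\text{for } F\in\Pc[\ep,1],\label{mass1}\\
 m(F)&\leq \cot(\pi\ep/2)\im Z(F)+\re Z(F) &&\text{for } F\in\Pc[0,1-\ep].\label{mass2}
\end{align}

We say that $\sigma$ is \emph{numerical} if there are perfect complexes $G_1,\dots,G_r$ on $X$ and complex numbers $z_j$ such that $Z=\sum_j z_j\,\chi(G_j,-)$ on every fibre. We then fix such an expression. Given a real combination $\theta=\sum_j x_j\,\chi(G_j,-)$, such as $\re Z$ or $\im Z$, and a family $\Ec$ on $q:X_T\to T$, put
\[
 \lambda_\Ec(\theta)=\sum_j x_j\det Rq_*R\mathcal{H}om(G_j,\Ec)\in\Pic(T)\otimes\mathbb{R}.
\]
The \emph{Bayer--Macr\`i class} on $\Mc$ is $\lambda_\Ec(\im Z)$, where $\Ec$ is the universal family.

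Following Halpern-Leistner and Robotis \cite{HLR}, we say that $\sigma$ has a \emph{mass--Hom bound} if the following holds for each $s\in S$, with $k$ the algebraic closure of $\kappa(s)$: for every perfect complex $G$ on $X_k$, there is a constant $c$ such that
\[
 \dim\Hom(G,F)\leq c\,m(F)\quad\text{for all } F\in\Dc_k.
\]
No uniformity in $s$ is required. Both properties are preserved by the action of $\mathbb{C}$. For singular fibres we need the following variant.

\begin{lemma}\label{lemma-masshom}
Suppose $\sigma$ has a mass--Hom bound, and let $k$ be as above. For every $E\in D^b(X_k)$ and every integer $a$, there is $c>0$ such that $\dim\Hom(E,F)\leq c\,m(F)$ for all $F\in\Dc_k\cap D^{\geq a}$.
\end{lemma}

\begin{proof}
Resolve $E$ by a bounded above complex of vector bundles, and let $G$ be the subcomplex of terms of degree at least $a-2$. Then $\Hom(E,F)=\Hom(G,F)$ for all $F\in D^{\geq a}$.
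\end{proof}

\subsection{Adequate Moduli Spaces}

Adequate moduli spaces \cite{Alp} abstract the properties of GIT quotients in arbitrary characteristic. The basic example is $[\Spec A/G]\to\Spec A^G$ for $G$ reductive. An adequate moduli space map is surjective and universally closed, commutes with flat base change, and takes disjoint closed substacks to disjoint closed subsets. Two points over an algebraically closed field have the same image exactly when their closures over that field meet \cite[Section 5]{Alp}.

A stack $\mathcal{X}$ of finite type over $S$ with affine diagonal is \emph{locally reductive} if every closed point is the image of a point $u$ under an affine \'etale morphism $[\Spec A/\GL_N]\to\mathcal{X}$ that induces an isomorphism of stabilisers at $u$. Now consider the graded rings
\[
 B=R[t]\qquad\text{and}\qquad B=R[s,t]/(st-\varpi),
\]
where $s$ and $t$ have degrees $1$ and $-1$. The stack $\mathcal{X}$ is \emph{$\Theta$-reductive} (resp.\ \emph{S-complete}) with respect to $R$ if, for the first (resp.\ second) ring, every $S$-morphism to $\mathcal{X}$ from the complement of the closed point of $[\Spec B/\mathbb{G}_m]$ extends over that point.

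\begin{theorem}[{\cite[Theorem 5.4 and Remark 5.5]{AHLH}}]\label{theorem-AHLH}
Let $\mathcal{X}$ be a locally reductive stack of finite type over $S$ with affine diagonal. If $\mathcal{X}$ is $\Theta$-reductive and S-complete with respect to every $R$, then it has an adequate moduli space, separated and of finite type over $S$. This space is proper if $\mathcal{X}\to S$ is universally closed.
\end{theorem}

\subsection{Ampleness}

A real line bundle is \emph{relatively ample} if it is a positive combination of relatively ample line bundles. We use Seshadri's criterion in the following form.

\begin{lemma}\label{lemma-seshadri}
Let $Y$ be a proper algebraic space over a Noetherian scheme $T$, and let $L\in\Pic(Y)\otimes\mathbb{R}$. Suppose that, for every integral closed subspace $V$ of positive dimension in a geometric fibre over a closed point of $T$, there are a projective variety $B$, a generically finite surjection $f:B\to V$, a smooth point $b\in B$ and $\eta>0$ such that
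\[
 f^*L\cdot\Gamma\geq\eta\,\mult_b\Gamma
\]
for all integral curves $\Gamma\subset B$ through $b$. Then $L$ is relatively ample, and $Y$ is a scheme.
\end{lemma}

\begin{proof}
Taking $V$ to be a curve shows that $L$ is nef on these fibres. For $V$ of any dimension $d$, let $\Delta$ be the exceptional divisor of the blow-up of $B$ at $b$. Then $f^*L-\eta\Delta$ is nef, so $(f^*L)^d\geq\eta^d>0$ by Kleiman's theorem. Thus $L^{\dim V}\cdot V>0$ for all $V$. The Nakai--Moishezon criterion holds for real line bundles on proper algebraic spaces over an algebraically closed field \cite[Theorem 1.6]{FM}. So each of these fibres is projective, and $L$ is ample on it.

Write $L=\sum x_jL_j$ with $L_j\in\Pic(Y)$. For a closed point $t$, the vector $(x_j)$ lies in the interior of a rational simplex whose vertices give ample classes on $Y_t$. The vertices remain ample over a neighbourhood of $t$, and finitely many such neighbourhoods cover $T$. Hence every rational vector close to $(x_j)$ gives a relatively ample class.
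\end{proof}

\section{Local Structure of the Stack of Complexes}

This section makes no use of stability. Recall that Lieblich's stack parametrises relatively perfect complexes whose fibres have no negative self-extensions. It is algebraic and locally of finite presentation over $S$ \cite{Lie}.

\begin{theorem}\label{theorem-local}
Let $\mathcal{X}$ be an open substack of Lieblich's stack that has affine diagonal. Let $s\in S$ be a closed point, let $k$ be the algebraic closure of $\kappa(s)$, and let
\[
 E=\bigoplus_i E_i^{\oplus n_i}\in\mathcal{X}(k),\qquad \End(E_i)=k,\qquad \Hom(E_i,E_j)=0\ \text{ for } i\neq j.
\]
Put $G=\prod_i\GL_{n_i}$. Then there are an affine $G$-scheme $U$ of finite type over $S$, a fixed point $u\in U(k)$, and an affine \'etale morphism $[U/G]\to\mathcal{X}$ that takes $u$ to $E$ and induces $G_k\cong\Aut(E)$.
\end{theorem}

\noindent\textit{Remark.} For semistable sheaves over $\mathbb{C}$, analytic charts of this shape were given by Toda \cite{Tod}. Adequate moduli spaces of quiver representations are treated in \cite{BDFHMT}. The reason we can do without linear reductivity is that every linear map we need to split has the form $\bigoplus f_{ij}\otimes\mathrm{id}_{\Hom(V_i,V_j)}$, where $V_i$ is the standard representation of $\GL_{n_i}$.

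\medskip

We first produce a smooth chart, and then slice it. We may assume that $S$ is affine.

\medskip
\noindent\textit{Construction.} Choose integers $a<b$ such that each $E_i$ has its cohomology in degrees $[a+2,b]$. By descending induction on $h$, we construct complexes on $X_k$
\[
 P_i=[P_i^a\to\cdots\to P_i^b],\qquad P_i^h=\OO(-m_h)^{\oplus r_{ih}},
\]
with differentials $d_i$ and morphisms $P_i\to E_i$. We require that $E_i^{(h)}:=\cone(P_i^{>h}\to E_i)$ lie in $D^{\leq h}$ for $a-1\leq h\leq b$, where $P_i^{>h}$ is the subcomplex of terms of degree greater than $h$. We also require that
\begin{equation}\label{vanishing}
 \Hom(\OO(-m_h),E_i^{(h)}[h+1])=0,\qquad H^{>0}(X_k,\OO(m_h-m_{h'}))=0
\end{equation}
for $a\leq h\leq b$ and $h<h'\leq b$. At step $h$, Serre's theorems give an $m_h$ for which \eqref{vanishing} holds and the maps $\OO(-m_h)[-h]\to E_i^{(h)}$ generate $H^h(E_i^{(h)})$ for all $i$. Finitely many such maps define $P_i^h$. At the end we have $\tau^{>a}P_i\cong E_i$.

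Let $V_i$ be the standard representation of $\GL_{n_i}$ over $S$, and regard $P=\bigoplus P_i\otimes V_i$ as a graded vector bundle on $X$. After shrinking $S$, the modules $H^0(X,\OO(m_h-m_{h'}))$ for $h<h'$ are free and commute with base change. So the differentials $d$ on $P$, with $d^2=0$, form an affine $G$-scheme $Y$ of finite type over $S$. It contains the fixed $k$-point $y=\bigoplus d_i\otimes 1$.

Exactness of the fibres of $(P,d)$ in degree $a+1$ is an open condition on $Y$. Where it holds, the cokernel of $d^a$ is flat over $Y$, by the local criterion for flatness. There $\tau^{>a}(P,d)$ is a bounded complex of flat sheaves, and its formation commutes with base change. We obtain an invariant open neighbourhood $Y^\circ$ of $y$ and a morphism
\[
 \rho:Y^\circ\to\mathcal{X},\qquad d\mapsto\tau^{>a}(P,d),
\]
which factors through $[Y^\circ/G]$.

\begin{lemma}\label{lemma-smooth}
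The morphism $\rho$ is smooth at $y$.
\end{lemma}

\begin{proof}
Let $A'\to A$ be a small extension of Artinian local rings over $S$, with kernel $J$ and residue field $\kappa$. Suppose we are given $E'\in\mathcal{X}(A')$, a point $d\in Y^\circ(A)$ centred at $y$, and an isomorphism $\rho(d)\cong E'_A$. Represent $E'$ by a bounded complex of $A'$-flat coherent sheaves, and let $I$ be its \v{C}ech complex of sheaves for a finite affine cover. The composite $(P_A,d)\to\rho(d)\cong E'_A$ is then represented by a chain map $f:P_A\to I_A$.

We lift $d^h$ and $f^h$ to $A'$ by descending induction on $h$. Suppose this has been done in degrees greater than $h$, and put
\[
 C^\bullet=\Hom\bigl(P_{A'}^h,\ \cone(P_{A'}^{>h}\to I)^\bullet\bigr).
\]
By the second vanishing in \eqref{vanishing}, this is a complex of flat $A'$-modules that commutes with base change, and $C^\bullet\otimes\kappa$ computes derived Hom. The first vanishing then gives $H^{h+1}(C^\bullet\otimes\kappa)=0$. The equations $d^{h+1}d^h=0$ and $f^{h+1}d^h=d_If^h$ say precisely that $(d^h,f^h)$ is, up to sign, a cocycle of degree $h$ in $C^\bullet\otimes A$. The obstruction to lifting it to a cocycle of $C^\bullet$ lies in $H^{h+1}(C^\bullet\otimes\kappa)\otimes J=0$.

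We end with a lift $d'$ of $d$ and a morphism $(P_{A'},d')\to E'$. As $E'\in D^{>a}$, this morphism factors uniquely through $\rho(d')$. The resulting map $\rho(d')\to E'$ lifts the given isomorphism, and so is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-local}]
\emph{Step 1: equations for the slice.} Let $Z_{ij}$ be the space of chain maps $P_i\to P_j[1]$ over $k$. The tangent space of $Y_k$ at $y$ is $\bigoplus Z_{ij}\otimes\Hom(V_i,V_j)$. The derivative of $\rho$ is induced by the natural maps
\[
 Z_{ij}\to\Hom(P_i,E_j[1])=\Ext^1(E_i,E_j),
\]
where the equality holds because $E_j\in D^{\geq a+2}$. Let $K_{ij}$ be the kernel of this map, and let $e_{ij}=\dim K_{ij}$.

The graded maps $P_i\to P_j$ of degree one form a free module over $S$. Among the coordinates for a basis of this module, choose $e_{ij}$ that restrict to a basis of $K_{ij}^\vee$. They define a $G$-equivariant morphism of $S$-schemes
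\[
 \psi:Y\to W:=\bigoplus_{i,j}\Hom(V_i,V_j)^{\oplus e_{ij}},
\]
whose derivative at $y$ takes $\ker d\rho$ isomorphically onto $W_k$.

The tangent space to the fibre of $\rho$ is an extension of $\ker d\rho$ by $\End(E)$. So by Lemma \ref{lemma-smooth} and the Jacobian criterion,
\[
 (\rho,\psi):Y^\circ\to\mathcal{X}\times_S W
\]
is smooth at $y$, of relative dimension $\dim\End(E)=\dim G$. Let $Y^1\subset Y^\circ$ be the invariant open set on which it is smooth of this relative dimension.

\emph{Step 2: moving the base point.} The entries of $\psi(y)$ are zero for $i\neq j$, and are scalar matrices for $i=j$. These scalars may be inseparable over $\kappa(s)$, and we now correct this.

Apply the construction above to $P_i$ alone. Let $F_i$ be the fibre over $E_i$ of the resulting map to Lieblich's stack. By Lemma \ref{lemma-smooth} and Step 1, the chosen coordinates define a morphism $F_i\to\mathbb{A}_k^{e_{ii}}$ that is smooth at $d_i$. Consider the open neighbourhood of $(d_i)$ in $\prod F_i$ consisting of those $(d_i')$ with $\bigoplus d_i'\otimes1\in Y^1$. Its image in $\prod\mathbb{A}_k^{e_{ii}}$ contains a nonempty open set, and hence a point whose coordinates are separable over $\kappa(s)$. So there is a fixed point
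\[
 u=\bigoplus d_i'\otimes 1\in Y^1(k)
\]
such that $\rho(u)\cong E$, the map $G_k\to\Aut(\rho(u))$ is an isomorphism, and $\psi(u)$ has separable coordinates.

After replacing $S$ by an affine \'etale neighbourhood of $s$, we can lift these scalars to functions on $S$. This gives a $G$-fixed section $w:S\to W$ through $\psi(u)$. Put $Y'=\psi^{-1}(w)$. It is an affine $G$-scheme containing $u$, and
\begin{equation}\label{chart}
 [(Y'\cap Y^1)/G]\to\mathcal{X}
\end{equation}
is smooth of relative dimension zero.

\emph{Step 3: shrinking.} At a field-valued point $d$, the kernel of the map on stabilisers induced by \eqref{chart} is the group of invertible elements of $1+I_d$. Here $I_d\subset\bigoplus\End(V_i)$ is the linear space of elements that commute with $d$ and act by zero on $\rho(d)$. This kernel is open in an affine space, so it is trivial as soon as it has dimension zero. It is trivial at $u$, and its dimension is upper semicontinuous. Hence \eqref{chart} is representable, and therefore \'etale, on an invariant open neighbourhood of $u$.

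The point $u$ is closed in $Y'$ and is fixed by $G$. Since $[Y'/G]\to\Spec\OO(Y')^G$ is an adequate moduli space, some invariant function vanishes on the complement of this neighbourhood but not at $u$. Let $U$ be its non-vanishing locus.

Finally, $\mathcal{X}$ has affine diagonal, so the base change of $[U/G]\to\mathcal{X}$ to an affine scheme is an algebraic space that is affine over $[U/G]$. It is therefore adequately affine, and so affine by \cite[Theorem 4.3.1]{Alp}.
\end{proof}

\section{Existence of the Moduli Space}

\subsection{Extending Objects and Quotients}

We use the identity $\Hom(E,F)\otimes_RK=\Hom(E_K,F_K)$ for $E,F\in\Dc_R$. It shows that a morphism over $K$ extends after multiplication by a power of $\varpi$. It also shows that a morphism in $\Ac_R$ with torsion-free target is zero if it is zero over $K$. The proof of part (a) below is Lo's argument for completeness of the heart \cite[Section 4]{Lo1}.

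\begin{lemma}\label{lemma-extension}
\textup{(a)} Every object of $\Ac_K$ is the generic fibre of a torsion-free object of $\Ac_R$.

\textup{(b)} If $E\in\Ac_R$ is torsion-free, then every quotient of $E_K$ in $\Ac_K$ extends to a unique torsion-free quotient of $E$.
\end{lemma}

\begin{proof}
(a) The HN factors extend by (F3). If $E$ and $F$ are torsion-free, then any class in $\Ext^1(E_K,F_K)$ extends after multiplication by a power of $\varpi$, and this does not change the isomorphism class of the middle term over $K$. An extension of torsion-free objects is torsion-free. Now use induction on the number of HN factors.

(b) Extend the quotient to a torsion-free object $Q'$ by (a). Extend a multiple of the projection to a morphism $E\to Q'$, and take its image. Given two torsion-free extensions, the kernel of either one maps to zero in the other, so they coincide.
\end{proof}

The next proposition is proved along the lines of \cite[Section 7]{AHLH}. We include the argument to make clear that the characteristic plays no role.

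\begin{pro}\label{pro-valuative}
The stack $\Mc$ is $\Theta$-reductive and S-complete with respect to every $R$.
\end{pro}

\begin{proof}
In each case we construct a graded $B$-module $\bigoplus_n E_n$ with $E_n\in\Ac_R$.

For $B=R[t]$, we are given $E\in\Mc(R)$ and a finite decreasing filtration of $E_K$ in $\Pc_K(1)$. By Lemma \ref{lemma-extension}(b), its steps extend to subobjects $E_n\subset E$ with $E/E_n$ torsion-free. The map $E_{n+1}\to E/E_n$ is zero over $K$, so $E_{n+1}\subset E_n$. Let $t$ act by these inclusions. Then $t$ is injective, and $\varpi$ is injective on its cokernel, because $E_n/E_{n+1}\subset E/E_{n+1}$.

For $B=R[s,t]/(st-\varpi)$, we are given $E,F\in\Mc(R)$ and an isomorphism $E_K\cong F_K$. Twisting by a character of $\mathbb{G}_m$ multiplies this isomorphism by a power of $\varpi$. So we may assume that $\varpi^lE\subset F\subset E$ in $\Ac_R$ for some $l$. Put $E_n=F$ for $n\leq0$, and $E_n=F\cap\varpi^nE$ for $n\geq 0$. Let $t$ act by inclusion and $s$ by multiplication by $\varpi$. Again $t$ is injective. Its cokernel vanishes in negative degrees, and for $n\geq0$ there are injections
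\[
 E_n/E_{n+1}\hookrightarrow\varpi^nE/\varpi^{n+1}E\cong E/\varpi E
\]
compatible with $s$. So $s$ is injective on the cokernel of $t$.

There are no negative Ext groups among the $E_n$. Hence in both cases $\bigoplus E_n$ defines a $\mathbb{G}_m$-equivariant complex on $X_B$, and this complex extends the given family. The sequence $E_n$ is constant for $n\ll0$, and for $n\gg0$ it is either zero or constant under $s$. So the complex has bounded coherent cohomology, and it is $B$-perfect because $B$ is regular.

The pushforward to $X_R$ of its fibre at the origin is the Koszul complex of $(t,\varpi)$, resp.\ $(t,s)$, on $\bigoplus E_n$. By the injectivity statements above, this is an object of $\Ac_R$. So the fibre lies in $\Ac$, by (F4). It has class $v$, and an object of $\Ac$ with $\im Z=0$ lies in $\Pc(1)$.
\end{proof}

\subsection{The Moduli Space and the Bayer--Macr\`i Class}

\begin{theorem}\label{theorem-proper}
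For every stability condition $\sigma$ over $S$, the stack $\Mc$ has an adequate moduli space $M$, which is proper over $S$. The geometric points of $M$ are the S-equivalence classes of semistable objects.
\end{theorem}

\begin{proof}
Over an algebraically closed field, a Jordan--H\"older filtration degenerates any semistable object to the sum of its stable factors. If $E'$ lies in the closure of a polystable object $E=\bigoplus E_i^{\oplus n_i}$, then $\dim\Hom(E_i,E')\geq n_i$ by semicontinuity. So $E$ embeds in $E'$ in $\Pc(1)$, and $E\cong E'$ because their central charges agree. Thus the closed points of a geometric fibre of $\Mc$ are the polystable objects.

Since $\Mc\to S$ is universally closed, a closed point of $\Mc$ lies over a closed point $s\in S$. It is represented by a polystable object over the algebraic closure of $\kappa(s)$, to which Theorem \ref{theorem-local} applies. Embed $G$ in $\GL_N$ by block diagonal matrices. Then $[U/G]=[(U\times^G\GL_N)/\GL_N]$, and $U\times^G\GL_N$ is affine because $\GL_N/G$ is. So $\Mc$ is locally reductive. Now apply Proposition \ref{pro-valuative} and Theorem \ref{theorem-AHLH}.
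\end{proof}

\begin{lemma}\label{lemma-descent}
If $\sigma$ is numerical, then the Bayer--Macr\`i class is the pullback of a class $\ell\in\Pic(M)\otimes\mathbb{R}$.
\end{lemma}

\begin{proof}
Consider the vectors $x\in\mathbb{R}^r$ for which $\theta_x=\sum x_j\,\chi(G_j,-)$ vanishes on $\Pc_k(1)$ for every field $k$. They form a subspace defined over $\mathbb{Q}$, which contains the coefficient vector of $\im Z$. So it suffices to descend a power of the line bundle $L=\lambda_\Ec(\theta_x)$ for each integral vector $x$ in this subspace.

At a polystable object $\bigoplus E_i^{\oplus n_i}$, the group $\prod\GL_{n_i}$ acts on $L$ by $\prod\det^{\theta_x(E_i)}=1$. So $L$ is trivial on the residual gerbe of every closed point. Work over an affine \'etale neighbourhood in $M$. By the definition of an adequate moduli space, a power of a trivialising section on the gerbe lifts to a section of some $L^n$. The zero locus of the lift has closed image in $M$, and this image misses the image of the gerbe. By quasi-compactness, one power of $L$ is trivial \'etale locally on $M$, and this power descends.
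\end{proof}

\section{Families over Curves}

In this section, $k$ is the algebraic closure of a residue field of $S$, and $C$ is a smooth connected projective curve of genus $g$ over $k$. Let $p$ and $q$ be the projections from $X_k\times C$ to $X_k$ and $C$. For a family $\Ec$ over $C$, define
\[
 \Phi=\Phi_\Ec:D^b(C)\to\Dc_k,\qquad \Phi(N)=Rp_*(\Ec\otimes^L q^*N).
\]
From now on $N$ is a line bundle. If all fibres of $\Ec$ lie in $D^{\geq a}$, then so does $\Phi(N)$. Riemann--Roch on $C$ gives
\begin{equation}\label{degree}
 \deg\lambda_\Ec(\theta)=\theta(\Phi(N))\qquad\text{when }\deg N=g-1.
\end{equation}
If $\theta$ vanishes on the fibres of $\Ec$, then \eqref{degree} holds for $N$ of any degree.

\subsection{Phases of the Transform}

For a closed point $x\in C$, the maps $N\to N|_x\cong N(x)|_x\to N[1]$ induce
\begin{equation}\label{elementary}
 \Phi(N)\to\Ec_x\to\Phi(N)[1].
\end{equation}
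Given morphisms $\alpha:A\to\Phi(N)$ and $\beta:\Phi(N)\to B$, we write $\alpha_x:A\to\Ec_x$ and $\beta_x:\Ec_x\to B[1]$ for the resulting composites.

\begin{lemma}\label{lemma-sections}
\textup{(a)} Suppose $\Ext^{<0}(A,\Ec_x)=0$ for all $x$. Then there is a vector bundle $\Hc$ on $C$, whose fibres embed in $\Hom(A,\Ec_x)$, such that
\[
 \Hom(A,\Phi(N))=H^0(C,\Hc\otimes N)
\]
functorially in $N$. If $\alpha\neq0$, then $\alpha_x\neq0$ for all but finitely many $x$.

\textup{(b)} Suppose $\Ext^{<0}(\Ec_x,B[1])=0$ for all $x$. If $\beta\neq0$, then $\beta_x\neq0$ for all but finitely many $x$.
\end{lemma}

\begin{proof}
(a) The complex $Rq_*R\mathcal{H}om(p^*A,\Ec)$ is bounded below with coherent cohomology, and its derived fibre at $x$ is $R\Hom(A,\Ec_x)$. These fibres have no negative cohomology. So the complex has none either, and its zeroth cohomology sheaf $\Hc$ is torsion-free, with fibres embedding in $\Hom(A,\Ec_x)$. The displayed formula follows by adjunction. Now $\alpha_x=0$ exactly when $\alpha$ factors through $\Phi(N(-x))$, that is, when the corresponding section vanishes at $x$.

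(b) In the same way, $Rq_*R\mathcal{H}om(\Ec,p^*B[1])$ has no negative cohomology, and its zeroth cohomology sheaf is a vector bundle $\Hc'$. Duality for $p$ gives
\[
 \Hom(\Phi(N),B)=H^0(C,\Hc'\otimes\omega_C\otimes N^{-1}).
\]
Here $\beta_x=0$ exactly when $\beta$ extends to $\Phi(N(x))$, that is, when the corresponding section vanishes at $x$.
\end{proof}

\begin{coro}\label{coro-phases}
If all $\Ec_x$ lie in $\Pc[\phi_1,\phi_2]$, then $\Phi(N)\in\Pc[\phi_1-1,\phi_2]$. In particular, if $\sigma$ is numerical and all $\Ec_x$ lie in $\Pc(1)$, then $\deg\lambda_\Ec(\im Z)\geq0$.
\end{coro}

\begin{proof}
Let $A$ and $B$ be the parts of the HN filtration of $\Phi(N)$ with phases greater than $\phi_2$ and less than $\phi_1-1$, respectively. Lemma \ref{lemma-sections} applies to them, and every $\alpha_x$ and $\beta_x$ vanishes for reasons of phase. So $A=B=0$. The last assertion, which is the nefness statement of \cite{BM}, follows from \eqref{degree}.
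\end{proof}

\subsection{Bounding Multiplicities}

The plan of this subsection is that of \cite{NTT}: bound a multiplicity by the mass of $\Phi(N)$, bound this mass for a well-chosen $N$, and remove the error term by passing to covers of $C$. In \cite{NTT} the line bundle is a very general point of a complex Picard variety. Our field may be countable, and we work instead at the generic point of the Picard scheme.

By (F1), we can fix $0<\delta\leq1/4$ such that no semistable object with $|Z|\leq2$ has phase in $(1-\delta,1)$.

\begin{pro}\label{pro-mass}
Suppose that every $\Ec_x$ lies in $\Pc(1)$ and has mass at most $1$, and that some $\Ec_x$ is stable. Then there is a line bundle $N$ such that
\[
 m(\Phi(N))\leq1+\cot(\pi\delta/2)\im Z(\Phi(N)).
\]
\end{pro}

\begin{proof}
Raising $\deg N$ by one adds $Z(\Ec_x)\in[-1,0)$ to $Z(\Phi(N))$. So there is a degree $e$ for which $0\leq\re Z(\Phi(N))\leq1$. For $N$ of this degree, let
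\[
 A\xrightarrow{\ \alpha\ }\Phi(N)\xrightarrow{\ \beta\ }B
\]
be the parts of the HN filtration with phases greater than $1-\delta$ and at most $1/2$. By Corollary \ref{coro-phases}, we have $A\in\Pc(1-\delta,1]$ and $B\in\Pc[0,1/2]$.

We claim that $N$ can be chosen so that $\beta_x\alpha_x=0$ for all $x$. Let $J=\Pic^e(C)$, and let $\Kc$ be the family over $J$ obtained by applying $\Phi$ to a Poincar\'e bundle. Take the HN filtration of $\Kc$ over the function field of $J$, and spread it out. By (F2), over a dense open set $J^\circ$ we obtain morphisms of families
\[
 \widetilde{A}\to\Kc\to\widetilde{B}
\]
that restrict to $\alpha$ and $\beta$ at every $N\in J^\circ(k)$. Fix such an $N$.

A tangent vector $\xi\in T_NJ=\Ext^1(N,N)$ gives each family $\Fc$ over $J^\circ$ a Kodaira--Spencer class $\kappa_\Fc:\Fc_N\to\Fc_N[1]$, which is natural in $\Fc$. Hence
\[
 \beta[1]\circ\kappa_\Kc\circ\alpha=(\beta\alpha)[1]\circ\kappa_{\widetilde{A}}=0.
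\]
Moreover $\kappa_\Kc=\Phi(\xi)$. When $\xi$ is the composite $N\to N|_x\to N[1]$, the morphism $\Phi(\xi)$ is the composite \eqref{elementary}. This proves the claim.

Suppose $A$ and $B$ are both nonzero. By Lemma \ref{lemma-sections} and (F2), there is a point $x$ with $\alpha_x\neq0$, $\beta_x\neq0$ and $\Ec_x$ stable. The objects $A$, $\Ec_x$ and $B[1]$ all lie in the abelian category $\Pc(1/2,3/2]$, on which $-\re Z$ is non-negative. Let $I$ be the image of $\alpha_x$ in this category. As a quotient of $A$ and a subobject of $\Ec_x$, it lies in $\Pc(1-\delta,1]$. Each of its HN factors has $-\re Z\leq1$, and so $|Z|\leq\sqrt2$. The choice of $\delta$ forces $I\in\Pc(1)$, and then $I=\Ec_x$ by stability. Thus $\alpha_x$ is an epimorphism and $\beta_x\alpha_x\neq0$, contradicting the claim.

So $A=0$ or $B=0$. If $B=0$, then $\Phi(N)\in\Pc(1/2,1]$, and $\re Z(\Phi(N))\geq0$ forces $\Phi(N)=0$. In either case $\Phi(N)\in\Pc[0,1-\delta]$, and \eqref{mass2} gives the result.
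\end{proof}

\begin{pro}\label{pro-multiplicity}
Suppose $\sigma$ is numerical and has a mass--Hom bound. Let $E\in\Pc_k(1)$ be stable, of mass at most $1$. Then there is $\eta>0$ with the following property. Let $\Ec$ be a family of objects of $\Pc(1)$ over any curve $C$, with $\Hom(E,\Ec_x)=0$ for some $x$. If $D\subset C$ is a nonzero effective divisor over which $\Ec$ is isomorphic to the constant family $E$, then
\[
 \deg\lambda_\Ec(\im Z)\geq\eta\deg D.
\]
\end{pro}

\begin{proof}
By (F3), there is an integer $a$ such that every object of $\Pc_k(1)$ with the same class as $E$ lies in $D^{\geq a+1}$. Let $c$ be the constant of Lemma \ref{lemma-masshom} for $E$ and $a$. Choose $N$ as in Proposition \ref{pro-mass}, and consider the exact triangle
\[
 \Phi(N(D))\to E^{\oplus\deg D}\to\Phi(N)[1].
\]
The bundle $\Hc$ that Lemma \ref{lemma-sections}(a) attaches to $E$ has a zero fibre, so it is zero. Hence $\Hom(E,\Phi(N(D)))=0$, and
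\[
 \deg D\leq\dim\Hom(E,\Phi(N)[1])\leq c\bigl(1+\cot(\pi\delta/2)\deg\lambda_\Ec(\im Z)\bigr).
\]
Pulling back along a finite cover of $C$ of degree $n$ multiplies both degrees by $n$, while $c$ and $\delta$ are unchanged. Letting $n\to\infty$ gives the result with $\eta=\tan(\pi\delta/2)/c$.
\end{proof}

\section{Projectivity}

\subsection{Moduli of Semistable Objects}

\begin{theorem}\label{theorem-main}
Let $\sigma$ be a numerical stability condition on $\Dc$ over $S$ with a mass--Hom bound. Then the stack of $\sigma$-semistable objects of any class and phase has an adequate moduli space $M$, whose geometric points are the S-equivalence classes. The space $M$ is a projective scheme over $S$, and the Bayer--Macr\`i class $\ell$ is relatively ample.
\end{theorem}

\begin{proof}
By Theorem \ref{theorem-proper} and Lemma \ref{lemma-descent}, it remains to check the hypothesis of Lemma \ref{lemma-seshadri}. Let $k$ be the algebraic closure of the residue field of a closed point $s\in S$, and let $V\subset M_k$ be integral, closed and of positive dimension.

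Over a finite extension $L$ of $k(V)$, the generic point of $V$ is represented by a direct sum of geometrically stable objects of phase $1$, possibly with repetitions. By Chow's lemma, some projective variety maps birationally onto $V$. Let $B$ be its normalisation in $L$, and let $f:B\to V$ be the induced map. The stable summands spread out to families $\Fc_1,\dots,\Fc_l$ of stable objects over a dense open set $B^\circ$, in such a way that $\bigoplus\Fc_j$ induces $f|_{B^\circ}$. Their masses add up to $1$. Choose a smooth closed point $b\in B^\circ$ at which $f$ is quasi-finite. Let $\eta$ be the least of the constants that Proposition \ref{pro-multiplicity} attaches to the objects $\Fc_{j,b}$.

Let $\Gamma\subset B$ be an integral curve through $b$, with normalisation $C$. Let $C^\circ$ be the preimage of $B^\circ$, and let $D$ be the scheme-theoretic preimage of $b$, so that $\deg D=\mult_b\Gamma$. All these data are defined over a finite extension of $\kappa(s)$. So (F3) extends the pullback of each $\Fc_j$ from $C^\circ$ to a family $\Ec_j$ of objects of $\Pc(1)$ over $C$. Since $M$ is separated, $\bigoplus\Ec_j$ induces the given map $C\to M$. Therefore
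\[
 f^*\ell\cdot\Gamma=\sum_j\deg\lambda_{\Ec_j}(\im Z),
\]
and every term is non-negative by Corollary \ref{coro-phases}.

As $f$ does not contract $\Gamma$, there are an index $j$ and a point $x\in C^\circ$ with $\Ec_{j,x}\not\cong\Fc_{j,b}$. Both objects are stable of phase $1$, so $\Hom(\Fc_{j,b},\Ec_{j,x})=0$. The family $\Ec_j$ is constant over $D$, because $D$ maps to the point $b$. Proposition \ref{pro-multiplicity} now gives $f^*\ell\cdot\Gamma\geq\eta\mult_b\Gamma$.
\end{proof}

\subsection{Quot Spaces}

Here we drop the normalisation of $Z(v)$. Let $T$ be a scheme of finite type over $S$, and let $\Ec$ be a family over $T$ with fibres in $\Ac$. A $T'$-point of $\Quot(\Ec,v)$ is an isomorphism class of morphisms of families $\Ec_{T'}\to\Qc$ such that, in the exact triangle
\[
 \Kc\to\Ec_{T'}\to\Qc\to\Kc[1],
\]
the fibres of $\Kc$ and $\Qc$ lie in $\Ac$, and those of $\Qc$ have class $v$. Because of (F2), this functor is an algebraic space locally of finite type over $T$ \cite[Section 11]{BLMNPS}. From now on, $\Kc$ and $\Qc$ denote the universal kernel and quotient.

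\begin{theorem}\label{theorem-quot}
Let $\sigma$ be a numerical stability condition on $\Dc$ over $S$ with a mass--Hom bound. Then $\Quot(\Ec,v)$ is a projective scheme over $T$, and $\lambda_\Qc(n\im Z-\re Z)$ is relatively ample for all $n\gg0$.
\end{theorem}

\begin{proof}
By (F2) and quasi-compactness, all fibres of $\Ec$ lie in $\Pc[\ep_0,1]$ for some $\ep_0>0$. The same then holds for their quotients. By \eqref{mass1}, the quotients of class $v$ have bounded mass. By (F1), there are finitely many possibilities for the list of classes of their HN factors. Extensions of bounded families are bounded, so (F3) shows that $\Quot(\Ec,v)$ is of finite type. Since $T$ is excellent, properness can be tested on discrete valuation rings essentially of finite type, and it follows from Lemma \ref{lemma-extension}(b).

By quasi-compactness again, there are $0<\ep<1$ and an integer $a$ such that all fibres of $\Kc$ lie in $\Pc[\ep,1]$ and all fibres of $\Qc$ lie in $D^{\geq a}$. Fix $n\geq\cot(\pi\ep/2)$, and put $L=\lambda_\Qc(n\im Z-\re Z)$. We check the hypothesis of Lemma \ref{lemma-seshadri}.

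The residue field of a closed point of $T$ is finite over a residue field of $S$. Let $k$ be its algebraic closure, and let $E\in\Ac_k$ be the corresponding fibre of $\Ec$. Given $V$, choose a projective variety $B$ with a birational morphism $f:B\to V$, and a smooth point $b$ at which $f$ is quasi-finite. Let $c$ be the constant of Lemma \ref{lemma-masshom} for $\Kc_b$ and $a$. Let $\Gamma$ be an integral curve through $b$, let $C$ be its normalisation, and let $D\subset C$ be the scheme-theoretic preimage of $b$. Pull $\Kc$ and $\Qc$ back to $C$.

Choose a line bundle $N$ of degree $g-1$ on $C$ with no cohomology. The transform of $N$ by the constant family $E$ is then zero, so
\[
 F:=\Phi_\Qc(N)\cong\Phi_\Kc(N)[1].
\]
Apply Corollary \ref{coro-phases} to both descriptions of $F$. The first shows that its phases are at most $1$, and the second shows that they are at least $\ep$. So \eqref{mass1} and \eqref{degree} give
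\begin{equation}\label{quotmass}
 m(F)\leq n\im Z(F)-\re Z(F)=f^*L\cdot\Gamma.
\end{equation}

Let $\Hc$ be the vector bundle that Lemma \ref{lemma-sections}(a) attaches to the object $\Kc_b$ and the family $\Qc$. The composite $p^*\Kc_b\to p^*E\to\Qc$ is a section of $\Hc$. If this section were zero, we would have $\Kc_b\subset\Kc_x$ inside $E$ for all $x$. These two subobjects have the same central charge, so they would be equal, and $f$ would contract $\Gamma$. Hence the section is nonzero. The composite restricts to zero over $D$, so it factors through $\Qc\otimes q^*\OO(-D)$. We obtain an injection $\OO(D)\hookrightarrow\Hc$, and hence
\[
 \mult_b\Gamma=h^0(N(D))\leq h^0(\Hc\otimes N)=\dim\Hom(\Kc_b,F)\leq c\,m(F).
\]
Together with \eqref{quotmass}, this gives $f^*L\cdot\Gamma\geq c^{-1}\mult_b\Gamma$.
\end{proof}

\noindent\textit{Remark.} By the action of $\mathbb{C}$, the theorem applies to every heart $\Pc(\phi,\phi+1]$. For sheaves on a curve, with $Z=-\chi+i\,\mathrm{rank}$, the polarisation is numerically that of Grothendieck.

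\subsection{The Distinguished Component}

Suppose that $X\to S$ satisfies the standing assumptions of \cite[Setup 8.1]{LLL}, and let $H$ be a relatively ample class. By \cite[Theorem 1.1]{LLL}, the manifold of stability conditions on $D^b(X)$ over $S$, for the lattice attached to $H$, has a nonempty distinguished component $\mathrm{Stab}^\dagger_H(D^b(X)/S)$. By \cite[Theorem 1.3]{LLL}, on a projective scheme over any field, every stability condition in the distinguished component satisfies the mass--Hom inequality over that field.

\begin{coro}\label{coro-dagger}
The conclusions of Theorems \ref{theorem-main} and \ref{theorem-quot} hold for every $\sigma\in\mathrm{Stab}^\dagger_H(D^b(X)/S)$. In particular, they hold on the whole distinguished component of any polarised projective scheme over any field.
\end{coro}

\begin{proof}
The class of an object in the lattice attached to $H$ is determined by its Hilbert polynomial. So $Z$ is a combination of the functions $\chi(\OO(j),-)$, and $\sigma$ is numerical.

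The family of stability conditions that defines the distinguished component is constructed fibre by fibre, and restriction to a fibre is continuous. So each $\sigma_s$ lies in the distinguished component of $X_s$, and the mass--Hom inequality holds over $\kappa(s)$. An object $F$ over the algebraic closure is defined over a finite extension $k'$. Pushing forward from $X_{k'}$ to $X_s$ preserves phases, and multiplies both $m(F)$ and $\dim\Hom(\OO(j),F)$ by $[k':\kappa(s)]$. So the inequality for $G=\OO(j)$ holds over the algebraic closure. The objects $G$ that satisfy such an inequality are closed under shifts, cones and direct summands, and therefore include all perfect complexes.
\end{proof}

\noindent\textit{Remark.} Theorem \ref{theorem-local} involves no stability condition, and Theorem \ref{theorem-proper} needs no mass--Hom bound. Our proofs of projectivity do need a central charge with values in $\mathbb{C}$. They apply to a polynomial stability condition, such as PT-stability, only when its semistable objects of the given class are those of a Bridgeland stability condition as above. We do not establish such a comparison here.

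\end{document}
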